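\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\eps{\varepsilon}

\begin{document}

\title{\textbf{Fast energy transfer and exponential stability in Fermi--Pasta--Ulam chains at low energy}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that certain Fermi--Pasta--Ulam chains, with a fixed number of particles and an explicit quartic potential, have solutions of arbitrarily small energy $E$ along which one fifth of the energy leaves one normal mode for others. The transfer takes a time of order $E^{-3/2}$, which is optimal. We also prove that, for any number of particles and almost all values of the parameters, the mode energies of the chain with fixed ends are stable for an exponentially long time.
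\end{abstract}

\section{Introduction and statement of the results}

\subsection{Introduction}

The Fermi--Pasta--Ulam chain with fixed ends \cite{FPU} is the system with Hamiltonian
\[ H=\sum_{n=1}^{N-1}\frac{p_n^2}{2}+\sum_{n=0}^{N-1}V(q_{n+1}-q_n),\qquad q_0=q_N=0, \]
where the potential is real analytic near the origin, with expansion
\[ V(r)=\frac{r^2}{2}+\alpha\frac{r^3}{3!}+\beta\frac{r^4}{4!}+\gamma\frac{r^5}{5!}+O(r^6). \]
For $1\le j\le N-1$, put
\[ x_j=\frac{j\pi}{2N},\qquad \omega_j=2\sin x_j,\qquad (Q_j,P_j)=\sqrt{2/N}\,\sum_n (q_n,p_n)\sin(2nx_j). \]
The energy of the $j$-th normal mode is $E_j=\frac12(P_j^2+\omega_j^2Q_j^2)$. These energies are conserved if $V$ is quadratic. Fermi, Pasta and Ulam expected a weak nonlinearity to redistribute them, and saw very little of this in their computations.

Here we fix $N$ and $V$ and let the total energy $E$ go to zero. We ask whether there are solutions along which a fraction of the energy, independent of $E$, passes from one mode to others. Kaloshin, Levi and Saprykina, who constructed such motions for a lattice of pendulums, state the existence of solutions with energy transfer in the Fermi--Pasta--Ulam model as an open problem \cite{KLS}. As far as we know, the rigorous results on this limit all go in the direction of stability.

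\subsubsection{KAM stability}

Nishida conjectured that most motions of low energy are quasi-periodic. This was proved by Rink \cite{Rin01,Rin06}, and extended by Henrici and Kappeler \cite{HK08,HK09}. They showed that the chain with fixed ends, and the periodic chain of odd length, have a Birkhoff normal form of order four that depends only on the actions, and they studied its non-degeneracy. The mode energies hardly vary on the resulting invariant tori, but these tori do not confine the other solutions.

\subsubsection{Nekhoroshev stability}

When the quartic normal form is convex, all solutions are stable for an exponentially long time, by Nekhoroshev's theorem \cite{Nek} in the form given for elliptic equilibria in \cite{FGB,Nie98,Pos}. Henrici and Kappeler observed that this applies when $\beta$ is close to the value $\alpha^2\ne0$ of the Toda lattice. Convexity fails for other parameters, for instance for the chain with fixed ends and $\alpha=0$ \cite{HK09}.

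\subsubsection{Long chains}

A different problem arises if $N$ grows as $E$ decreases. Long waves are then nearly resonant and interact through the Korteweg--de Vries equation, and one asks how long the energy stays in a packet of low modes. We refer to \cite{BP06,BP26} and to the survey \cite{BCM}. We do not study this regime.

\subsubsection{Exact resonances}

It was proposed in \cite{OVPL} that exact resonances between the linear frequencies drive thermalization at weak nonlinearity. Bustamante, Hutchinson, Lvov and Onorato \cite{BHLO} found that five-wave resonances exist in periodic chains whose length is a multiple of three, greater than six. The resonances used below are of this kind. Their existence does not by itself produce a transfer of energy. They act at a rate of order $E^{3/2}$, while the nonlinear corrections to the frequencies have the larger order $E$. In general, a very small exchange is therefore enough to take the solution out of resonance.

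\subsubsection{Heuristic description of the proof}

Let $k$ be a resonance vector, and let $A$ be the Hessian of the quartic normal form. The resonant term moves the actions $I$ in the direction $k$, and the nonlinear detuning is $\langle Ak,I\rangle$. If $\langle Ak,k\rangle=0$, the detuning is constant during this motion, and we may take it to be zero. The integrable part is then constant on a segment of rational direction, a so-called channel of superconductivity. Such segments are a classical source of examples of instability \cite{Nek}. Bounemoura and Kaloshin \cite{BK} proved that, in two degrees of freedom, a generic perturbation has orbits drifting along them. We use their technique of normalizing along the whole segment and checking that the resonant phase stays locked.

For the chain we cannot choose the perturbation, and the channel has to be found. It comes from the two identities
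\[ \sum_{i=0}^{2}\sin\Big(v+\frac{2\pi i}{3}\Big)=0,\qquad \sum_{i=0}^{2}\sin^2\Big(v+\frac{2\pi i}{3}\Big)=\frac32 . \]
The first gives a resonance $k$ between three modes. The second makes $\langle Ak,k\rangle$ proportional to $3\alpha^2-\beta$. This resonance is absent from the cubic terms, but it appears at order five, multiplied by the action of a fourth mode. We compute its coefficient and show that it does not vanish.

For stability, we use the fact that the linear frequencies are algebraic, so that only exact resonances matter. It is then enough to control $A$ on subspaces spanned by them, and no convexity is needed.

\subsubsection{Prospects}

We obtain energy transfer only for special values of $\beta/\alpha^2$. Theorem~\ref{stab} shows that a restriction of this kind is necessary for a transfer in polynomial time. We do not decide whether a slower transfer occurs for the other values, and we prove nothing about equipartition. Our energy thresholds depend on the number of particles.

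\subsection{Main results}

\subsubsection{Conventions}

For small $E$, the set $\{H\le E\}$ has a compact connected component containing the origin. We only consider solutions in this component. Unless otherwise stated, positive constants $a,c,C$ may depend on the length of the chain and on $V$, but not on $E$.

We call the chain \emph{exponentially stable} if every solution of sufficiently small energy $E$ satisfies
\[ \max_j|E_j(t)-E_j(0)|\le CE^{21/20},\qquad |t|\le\exp(E^{-a}). \]

\subsubsection{Statements}

Our first result gives solutions with energy transfer.

\begin{theorem}\label{transfer}
Assume that $\beta=3\alpha^2\neq0$. Let $N\ge18$ be a multiple of $3$, and put $M=2N/3$. For every sufficiently small $E>0$, the chain with fixed ends has a solution of energy $E$ such that
\[ E_{M+2}(0)-E_{M+2}(T)\ge cE \qquad\text{for some } 0<T\le CE^{-3/2}. \]
If $N$ does not divide $420$, one can take $c=1/5$. The initial conditions of such solutions fill a fraction at least $C^{-1}\sqrt E$ of the volume of $\{H\le E\}$.
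\end{theorem}

For example, the theorem applies to the strictly convex potential $V(r)=r^2/2+r^3/3+r^4/2$. The second result shows that this behaviour is exceptional.

\begin{theorem}\label{stab}
For every $N\ge2$ there is a set $\mathcal E_N\subset\R$ of Hausdorff dimension zero such that the chain with fixed ends is exponentially stable whenever $\alpha\ne0$ and $\beta/\alpha^2\notin\mathcal E_N$. It is also exponentially stable in each of the following cases, in which $\alpha=0$ is allowed:
\begin{itemize}
\item[(i)] $N$ is a prime or a power of $2$;
\item[(ii)] $N$ is a power of an odd prime, and $\beta\neq3\alpha^2$;
\item[(iii)] $N$ has exactly one odd prime divisor, and $\beta\notin[3\alpha^2,4\alpha^2]$.
\end{itemize}
\end{theorem}

Case (i), in which the linear frequencies are rationally independent, is classical and is listed for completeness. Together, the two theorems give an exact criterion for infinitely many lengths.

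\begin{corollary}
Let $N\ge27$ be a power of $3$, and let $\alpha\neq0$. The chain with fixed ends is exponentially stable if and only if $\beta\ne3\alpha^2$.
\end{corollary}

Finally, consider the periodic chain $q_{n+L}=q_n$, with $\sum q_n=\sum p_n=0$. For odd $L$, each linear frequency belongs to two modes. Here the transfer occurs for many more parameters.

\begin{theorem}\label{periodic}
Let $L$ be an odd multiple of $3$, and let $m$ be an integer such that $L$ does not divide $15m$. Assume that $\alpha\ne0$, $\gamma=0$ and
\begin{equation}\label{ratio}
\frac{\beta}{\alpha^2}=1+\frac{10}{3+4\sin^2(3\pi m/L)} .
\end{equation}
For every sufficiently small $E>0$, the periodic chain has a solution of energy $E$ along which the total energy of the two modes of some frequency changes by at least $cE$ in a time at most $CE^{-3/2}$.
\end{theorem}

As $L$ and $m$ vary, the values \eqref{ratio} are dense in the interval $[17/7,13/3]$.

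\subsubsection{Comments on the statements}

The exponent $3/2$ cannot be lowered. Since the normal form of order four depends only on the actions, every solution satisfies
\[ |E_j(t)-E_j(0)|\le C\big(E^{3/2}+E^{5/2}|t|\big). \]

Theorem~\ref{transfer} needs no assumption on the terms of $V$ of degree five or more. The energy lost by the mode $M+2$ goes to the modes $2$ and $M-2$. The fraction that the proof gives tends to $1/2$ as $N\to\infty$; see \eqref{fraction}.

The potential is often written $r^2/2+\alpha' r^3/3+\beta' r^4/4$. In that notation, the condition $\beta=3\alpha^2$ reads $\beta'=2\alpha'^2$.

\section{Proof of Theorems~\ref{transfer}, \ref{stab} and \ref{periodic}}

In \S\ref{s21} we introduce wave variables, and in \S\ref{s22} we compute the normal form up to order five. In \S\ref{s23} we prove one criterion for drift and one for confinement near an elliptic equilibrium. They are applied to the chain in \S\ref{s24}. We write $|\cdot|$ for the $\ell^1$ norm of an integer vector and for the supremum norm of any other vector, and $\|\cdot\|$ for the Euclidean norm.

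\subsection{Preliminary reductions}\label{s21}

\subsubsection{Wave variables}

Consider the periodic chain of any length $L$, and put $r_n=q_{n+1}-q_n$. Then
\begin{equation}\label{motion}
\ddot r_n=V'(r_{n+1})-2V'(r_n)+V'(r_{n-1}),\qquad \sum_n r_n=0 .
\end{equation}
A \emph{wave} is an angle $x\in(\pi/L)\Z$, taken modulo $2\pi$, with $\sin x\ne0$. We define complex coordinates $b(x)=\overline{b(-x)}$ by
\[ r_n=\sum_x b(x)e^{i(2n+1)x},\qquad p_n=-\sum_x b(x)e^{2inx}. \]
The quadratic part of the Hamiltonian is $H_2=L\sum_x b(x)b(-x)$, and its flow is $\dot b(x)=-2i\sin x\,b(x)$. Hence the only non-zero Poisson brackets are
\[ \{b(x),b(-x)\}=-\frac{i\sin x}{L}. \]
The shift $n\mapsto n+1$ acts by $b(x)\mapsto e^{2ix}b(x)$. The reflection $(q_n,p_n)\mapsto(-q_{-n},-p_{-n})$ acts by $b(x)\mapsto-b(\pi-x)$.

\subsubsection{Fixed ends}

For $L=2N$, the fixed space of the reflection is the phase space of the chain with fixed ends, as in \cite{Rin06,HK09}. On this space, both the Hamiltonian and the symplectic form are twice those of the chain with fixed ends. There we have $b(\pm\pi/2)=0$ and
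\begin{equation}\label{restrict}
b(x_j)=-b(\pi-x_j)=\sqrt{\frac{\sin x_j}{2N}}\;z_j,\qquad z_j=\frac{\omega_jQ_j+iP_j}{\sqrt{2\omega_j}} .
\end{equation}
The actions are $I_j=|z_j|^2$, so that $E_j=\omega_jI_j$.

\subsubsection{Resonant waves}

A tuple of waves $(y_1,\dots,y_s)$ is \emph{resonant} if $\sum y_i\in\pi\Z$ and $\sum\sin y_i=0$. The identity
\begin{equation}\label{pair}
(\sin x+\sin y)^2-\sin^2(x+y)=4\sin^2\Big(\frac{x+y}2\Big)\sin x\sin y
\end{equation}
shows that there are no resonant triples. Consequently, a resonant quintuple never contains both $x$ and $-x$.

We use the following result of Rink and Beukers \cite{Rin01}; see also \cite{HK08}. Up to order, every resonant quadruple has one of the forms
\begin{equation}\label{quad}
(x,-x,y,-y),\qquad\text{or}\qquad (x,x+\pi,y,y+\pi)\ \text{ with }\ x+y\in\tfrac\pi2+\pi\Z .
\end{equation}
The second form requires $L$ to be even.

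Finally, we put $P(x,-x)=0$ and, for $y\ne-x$,
\begin{equation}\label{P}
P(x,y)=\frac{\sin^2(x+y)}{(\sin x+\sin y)^2-\sin^2(x+y)}=\frac12\big(\csc x\csc y+\cot x\cot y-1\big).
\end{equation}

\subsection{Normal forms}\label{s22}

\subsubsection{The resonant coefficients}

We remove the non-resonant terms of degrees three, four and five from the periodic chain by the usual Birkhoff transformations, generated by polynomials without resonant terms. Their composition $\Phi$ is analytic, symplectic and tangent to the identity, and it commutes with the shift and the reflection. We obtain
\[ H\circ\Phi=H_2+Z_4+Z_5+O(|b|^6), \]
\[ Z_s=\frac{L}{s!}\sum_{\text{resonant}}\cos(y_1+\dots+y_s)\,\Gamma_s(y_1,\dots,y_s)\,b(y_1)\cdots b(y_s), \]
with symmetric coefficients $\Gamma_s$. Restricting to the fixed space of the reflection and dividing by two, we get a normal form for the chain with fixed ends.

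\begin{lemma}\label{tree}
With $P_{ij}=P(y_i,y_j)$, we have
\[ \Gamma_4=\beta+\alpha^2(P_{12}+P_{13}+P_{23}),\qquad \Gamma_5=\gamma+\alpha\beta\sum P_{ij}+\alpha^3\sum P_{ij}P_{kl}. \]
The first sum is over the $10$ pairs in $\{1,\dots,5\}$, and the second is over the $15$ sets of two disjoint pairs.
\end{lemma}

\begin{proof}
For a tuple $S=(y_1,\dots,y_s)$, let $X_S=\sum y_i$ and $\Omega_S=\sum\sin y_i$. Since $\Phi$ commutes with the shift, we can write
\[ r_n\circ\Phi=\sum_{s\ge1}\frac1{s!}\sum_S\rho_S\,b(y_1)\cdots b(y_s)\,e^{i(2n+1)X_S}, \]
with $\rho_S$ symmetric and $\rho_S=1$ for $s=1$. The function $(V'(r_n)-r_n)\circ\Phi$ has an expansion of the same form, with coefficients
\[ W_S=\sum_{\mathcal P}V^{(\#\mathcal P+1)}(0)\prod_{S'\in\mathcal P}\rho_{S'} . \]
Here $\mathcal P$ runs over the partitions of the entries of $S$ into at least two blocks.

In the new coordinates, the time derivative is $D_2+D_4+D_5+\cdots$, where $D_2$, $D_4$, $D_5$ are the brackets with $H_2$, $Z_4$, $Z_5$. For $s\le4$, equation \eqref{motion} therefore gives
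\begin{equation}\label{rec}
-4\Omega_S^2\rho_S+Y_S=-4\sin^2X_S\,(\rho_S+W_S),
\end{equation}
where $Y_S$ collects the terms containing $D_4$ or $D_5$.

For $s=2$ we have $Y_S=0$, and so $\rho_{(x,y)}=\alpha P(x,y)$. When $y=-x$, this follows instead from $\sum r_n=0$.

Now let $s\in\{3,4\}$, and suppose that $(S,y)$ is resonant. The wave $y$ is determined by $S$. We have $\Omega_S^2=\sin^2X_S=\sin^2y$, so $\rho_S$ cancels from \eqref{rec}. Put $\epsilon=\cos(X_S+y)=\pm1$. The coefficient of $S$ in $D_{s+1}b(-y)$ is $i\epsilon\sin y\,\Gamma_{s+1}(S,y)$. The operator $D_2$ multiplies both $b(-y)$ and the monomial of $S$ by $2i\sin y$, and $e^{-i(2n+1)y}=\epsilon e^{i(2n+1)X_S}$. Hence $D_2D_{s+1}+D_{s+1}D_2$, applied to the linear part of $r_n\circ\Phi$, contributes $-4\sin^2y\,\Gamma_{s+1}(S,y)$ to $Y_S$.

If $s=3$, there is no other contribution. Thus $\Gamma_4=W_S$, which is the first formula.

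If $s=4$, take any triple $S'$ in $S$. It has the same values of $\Omega^2$ and $\sin^2X$ as the complementary pair $S''$ in the quintuple, and these two values are different by \eqref{pair}. So $S'$ is not part of a resonant quadruple. It follows that $D_4$ contributes neither to $Y_{S'}$ nor to $Y_S$. We conclude that $\rho_{S'}=P(S'')W_{S'}$ and $\Gamma_5=W_S$. Listing the partitions of four elements, we find
\[ W_S=\gamma+\alpha\beta\sum_{i<j\le4}P_{ij}+\alpha^3(P_{12}P_{34}+P_{13}P_{24}+P_{14}P_{23})
+\alpha\sum_{i\le4}P_{i5}\Big(\beta+\alpha^2\sum_{\substack{k<l\le4\\ k,l\ne i}}P_{kl}\Big), \]
which is the second formula.
\end{proof}

\subsubsection{The normal form of order four}

Define a symmetric matrix $B$ on $\R^{N-1}$ by
\[ (BI)_j=\cos(2x_j)I_j-2\sin(2x_j)I_{N-j}\quad(j\ne N/2),\qquad (BI)_{N/2}=-I_{N/2}. \]
Here and below, terms with the index $N/2$ are absent if $N$ is odd. The $2\times2$ blocks of $B$ have determinant $-\cos^2 2x_j-4\sin^2 2x_j$, so $B$ is invertible.

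The next proposition is due to Henrici and Kappeler \cite{HK08,HK09}. We derive it in our notation because its exact coefficients matter.

\begin{proposition}\label{four}
For the chain with fixed ends,
\begin{equation}\label{Z4}
16N\,Z_4=(3\alpha^2-\beta)\|I\|^2+(\beta-\alpha^2)\big(\langle BI,I\rangle+2(\omega\cdot I)^2\big).
\end{equation}
For the periodic chain of odd length, with $\omega_x=2\sin x$ and $I_x=L|b(x)|^2/\sin x$ for $0<x<\pi$,
\begin{equation}\label{Z4per}
4L\,Z_4=\sum_{0<x<\pi}\big(\alpha^2-(\beta-\alpha^2)\sin^2x\big)I_x^2+\tfrac12(\beta-\alpha^2)(\omega\cdot I)^2 .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{tree} and \eqref{P}, we have $\Gamma_4=\beta-\alpha^2$ on all the quadruples \eqref{quad}, except on $(x,x,-x,-x)$, where there is an additional term $\alpha^2/\sin^2x$. For odd $L$, this gives \eqref{Z4per}.

For fixed ends, all these monomials are functions of the actions, by \eqref{restrict}. The additional terms add up to $\alpha^2\|I\|^2/(8N)$. The rest is $\beta-\alpha^2$ times the average of $\sum_{n=0}^{N-1}r_n^4/24$ over the arguments of the $z_j$. The average of $r_n^4$ is $\frac34(\sum_j u_j)^2-\frac38\sum_j u_j^2$, where $u_j=(8/N)I_j\sin x_j\cos^2((2n+1)x_j)$. Moreover,
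\[ \sum_{n=0}^{N-1}\cos^2((2n+1)x_j)\cos^2((2n+1)x_l)=\frac N8\,(2+\delta_{jl}-\delta_{j+l,N}). \]
Writing $s_j=\sin x_j$, we obtain
\[ 8N\,Z_4=\alpha^2\|I\|^2+(\beta-\alpha^2)\Big((\omega\cdot I)^2-\sum_j s_j^2I_j^2-2\sum_j s_js_{N-j}I_jI_{N-j}+\tfrac12I_{N/2}^2\Big). \]
This is \eqref{Z4}, since $2s_j^2=1-\cos2x_j$ and $2s_js_{N-j}=\sin 2x_j$.
\end{proof}

\subsubsection{A coefficient of order five}

\begin{proposition}\label{five}
Let $v$, $v\pm2\pi/3$ and $y$ be waves such that $3v+2y\in\pi\Z$. Then the quintuple
\begin{equation}\label{quint}
(v,\ v+2\pi/3,\ v-2\pi/3,\ y,\ y+\pi)
\end{equation}
is resonant, and its coefficient is
\[ \Gamma_5=\gamma-\alpha^3-\tfrac12\alpha(\beta-\alpha^2)(11+3\cot^2y). \]
\end{proposition}

As expected, this vanishes for the Toda lattice, where $\beta=\alpha^2$ and $\gamma=\alpha^3$.

\begin{proof}
Resonance is clear. Call the first three waves $v_1,v_2,v_3$, and put $a_i=\csc v_i$, $c_i=\cot v_i$ and $c=\cot y$. The $c_i$ are the roots of $X^3-3X=(3X^2-1)\cot3v$. Therefore
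\[ \sigma:=\sum_i c_i=3\cot3v,\qquad \sum_{i<j}c_ic_j=-3,\qquad c_1c_2c_3=-\sigma/3 . \]
Since $\cot3v=-\cot2y$, we have $c\sigma=\frac32(1-c^2)$. Let $l$ denote the index other than $i,j$. From $\sum\sin v_i=\sum\cos v_i=0$ we get $\sum_{i<j}a_ia_j=\sum_{i<j}a_ia_jc_l=0$. By \eqref{P},
\[ \sum_{i<j}P(v_i,v_j)=-3,\qquad \sum_{i<j}P(v_i,v_j)c_l=-\sigma, \]
\[ P(v_i,y)+P(v_i,y+\pi)=c_ic-1,\qquad P(y,y+\pi)=-1 . \]
The first sum in the formula for $\Gamma_5$ is thus $c\sigma-7=-\frac12(11+3c^2)$. The second sum has three parts:
\begin{align*}
P(y,y+\pi)\sum_{i<j}P(v_i,v_j)&=3,\\
\sum_{i<j}P(v_i,v_j)(c_lc-1)&=3-c\sigma,\\
\sum_{i\ne j}P(v_i,y)P(v_j,y+\pi)&=\frac14\sum_{i\ne j}\big((c_ic-1)(c_jc-1)-a_ia_j\csc^2y\big)=\frac32-\frac32c^2-c\sigma .
\end{align*}
Their total is $\frac12(9+3c^2)$, and the formula follows.
\end{proof}

\subsection{Drift and confinement}\label{s23}

In this subsection, we consider a real analytic Hamiltonian near the origin of $\C^d$, of the form
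\begin{equation}\label{general}
H(z)=\omega\cdot I+\tfrac12\langle AI,I\rangle+Z_5+O(|z|^6),\qquad z_j=\sqrt{I_j}\,e^{-i\theta_j}.
\end{equation}
The $\omega_j$ are positive, $A$ is symmetric, and $Z_5$ is a homogeneous quintic polynomial commuting with $\omega\cdot I$. We put
\[ \cR=\{m\in\Z^d : m\cdot\omega=0\},\qquad \cR_5=\{m\in\cR : 0<|m|\le5\}, \]
so that $Z_5=\sum_{m\in\cR_5}g_m(I)e^{im\cdot\theta}$.

\subsubsection{Drift along a channel}

Let $k\in\cR_5$, and let $\Sigma=\{I^0+sk : 0\le s\le s_0\}$ be a segment in $(0,\infty)^d$. We assume:

\medskip
$(C.1)$ $\langle Ak,k\rangle=\langle Ak,I^0\rangle=0$;

\smallskip
$(C.2)$ the function $g=g_k$ is real and does not vanish on $\Sigma$;

\smallskip
$(C.3)$ $\langle Am,I\rangle\ne0$ for all $I\in\Sigma$ and $m\in\cR_5\setminus\{\pm k\}$.

\begin{proposition}\label{drift}
Assume $(C.1)$--$(C.3)$, and let $\eta>0$. For every small $\eps>0$, there is a set of initial conditions of volume at least $c\,\eps^{2d+1}$ whose solutions satisfy
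\[ |\eps^{-2}I(0)-I^0|\le\eta,\qquad|\eps^{-2}I(T)-I^0-s_0k|\le\eta \]
for some $0<T\le C\eps^{-3}$. The constants do not depend on $\eps$, and the set contains a point that depends continuously on $\eps$.
\end{proposition}

\begin{proof}
Replace $H$ by $\eps^{-2}H(\eps z)$. Fix a compact neighbourhood $U\subset(0,\infty)^d$ of $\Sigma$ on which $(C.2)$ and $(C.3)$ still hold, and let $g_0=\min_U|g|$. The function
\[ \chi=\sum_{m\in\cR_5\setminus\{\pm k\}}\frac{g_m(I)}{i\langle Am,I\rangle}\,e^{im\cdot\theta} \]
is analytic near $\T^d\times U$ and commutes with $\omega\cdot I$. The time-one map of $\eps\chi$ is $O(\eps)$-close to the identity. It transforms the Hamiltonian into
\[ \omega\cdot I+\tfrac12\eps^2\langle AI,I\rangle+2\eps^3g(I)\cos\varphi+\eps^4F(\theta,I)+O(\eps^5),\qquad\varphi=k\cdot\theta . \]
Here $F=\sum F_m(I)e^{im\cdot\theta}$ is a trigonometric polynomial independent of $\eps$, and the remainder is estimated in $C^1$.

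Let primes denote derivatives with respect to $\tau=\eps^3t$, and put $u=\eps^{-1}\langle Ak,I\rangle$. Since $\langle Ak,k\rangle=0$, the equations of motion give
\begin{align}
I'&=2g(I)\sin\varphi\;k+O(\eps), & \theta'&=\eps^{-3}\omega+\eps^{-1}AI+O(1),\label{eqI}\\
\varphi'&=u+2(k\cdot\nabla g)\cos\varphi+O(\eps), & u'&=-\langle Ak,\partial_\theta F\rangle+O(\eps).\label{eqphi}
\end{align}
Choose $\varphi_0=\pm\pi/2$ so that $g\sin\varphi_0>0$ on $\Sigma$. For a small constant $\kappa>0$, consider the initial conditions
\begin{equation}\label{data}
|I-I^0|\le\kappa,\qquad|u|\le\kappa,\qquad|\varphi-\varphi_0|\le\kappa .
\end{equation}
By $(C.1)$, they fill a volume at least $c\,\eps$, and they include a fixed point of phase space with $I=I^0$.

Let $s(\tau)=\int_0^\tau2g\sin\varphi$. We follow the solution until the first time $\tau_*$ at which $s=s_0$ or $|\varphi-\varphi_0|=1$. Up to that time,
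\[ s'\ge g_0,\qquad \tau\le s_0/g_0,\qquad I(\tau)=I(0)+s(\tau)k+O(\eps). \]
In particular, $I$ cannot leave $U$ before $\tau_*$ if $\kappa$ and $\eps$ are small. We claim that
\begin{equation}\label{claim}
u(\tau)-u(0)=O(\eps^{1/3}),\qquad 0\le\tau\le\tau_* .
\end{equation}

By \eqref{eqphi}, it suffices to bound $\int_0^\tau F_m(I)e^{i\psi}$, where $\psi=m\cdot\theta$, for the finitely many harmonics with $\langle Ak,m\rangle\ne0$. If $m\notin\cR$, then $\psi'=\eps^{-3}(m\cdot\omega+O(\eps^2))$, and an integration by parts bounds the integral by $O(\eps^2)$.

If $m\in\cR$, then $\psi'=\lambda/\eps+O(1)$ with $\lambda=\langle Am,I\rangle$. The function $\lambda$ may vanish. However, $\lambda'=s'\langle Am,k\rangle+O(\eps)$ is bounded and bounded away from zero. So the times at which $|\lambda|\le\eps^{1/3}$ form an interval of length $O(\eps^{1/3})$. On the at most two remaining intervals, we write
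\[ e^{i\psi}=\frac{\eps}{i\lambda}\,(e^{i\psi})'+O(\eps^{2/3}) \]
and integrate by parts. Since $\eps/\lambda^2\le\eps^{1/3}$ there, the result is $O(\eps^{1/3})$. This proves \eqref{claim}.

Now $|\cos\varphi|\le|\varphi-\varphi_0|$. By \eqref{eqphi}, \eqref{claim} and Gronwall's inequality,
\[ |\varphi-\varphi_0|\le C(\kappa+\eps^{1/3})<1,\qquad 0\le\tau\le\tau_*, \]
if $\kappa$ and $\eps$ are small. Hence $s(\tau_*)=s_0$. Undoing the symplectic transformation and the scaling completes the proof.
\end{proof}

\subsubsection{Confinement}

Let $\Pi_\Lambda$ denote the orthogonal projection onto a subspace $\Lambda$. We introduce the following condition.

\medskip
$(D)$ There are $c,\nu>0$ such that, for every integer $K\ge1$ and every subspace $\Lambda$ spanned by vectors $m\in\cR$ with $|m|\le K$,
\[ \|\Pi_\Lambda Aw\|\ge cK^{-\nu}\|w\|,\qquad w\in\Lambda . \]

This is a Diophantine steepness condition in the sense of Niederman \cite{Nie07}, imposed only on the exact resonances. Conditions of this type were used near elliptic equilibria in \cite{Bou11,Nie12}. The proof below is Nekhoroshev's argument of decreasing multiplicity, with no attempt at good exponents.

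\begin{proposition}\label{confine}
Assume that the $\omega_j$ are algebraic and that $(D)$ holds. Then every solution of \eqref{general} of small energy $E$ satisfies $|I(t)-I(0)|\le CE^{21/20}$ for $|t|\le\exp(E^{-a})$.
\end{proposition}

\begin{proof}
Put $\eps=\sqrt E$, and use $z/\eps$ and $\eps^2t$ as new variables. The Hamiltonian becomes $h(I)+\eps f$, with
\[ \Omega(I):=\nabla h(I)=\eps^{-2}\omega+AI . \]
By conservation of energy, the solution stays in a fixed polydisc $|z|\le\rho$. For small $\eps$, the function $f$ is holomorphic and uniformly bounded on the complex polydisc of radius $\rho+2$.

For a small constant $a_0>0$ and a large constant $C_1$, set
\[ K=\lfloor\eps^{-a_0}\rfloor^2,\qquad\delta_i=\eps^{1/5}K^{(d+\nu+2)i},\qquad r_i=\frac{\delta_{i+1}}{C_1K}. \]
We take $a_0$ so small that $\delta_{d+1}\le\eps^{1/10}$. Then, for $0\le i\le d$ and small $\eps$,
\begin{equation}\label{sizes}
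\eps^{1/5}\le r_i\le\eps^{1/10},\qquad \eps K^{2d+1}=o(r_i^3),\qquad\eps K^{d+1}r_i^{-2}\le\eps^{1/2}.
\end{equation}

Call a point $I$ on the solution \emph{$i$-resonant} if there are $i$ independent integer vectors $m$ with $|m|\le K$ and $|m\cdot\Omega(I)|\le\delta_i$. Such vectors satisfy $|m\cdot\omega|\le C\eps^2K$. Since $\omega$ is algebraic, Liouville's inequality gives $|m\cdot\omega|\ge c|m|^{-C}$ for $m\notin\cR$. So, if $a_0$ is small, these vectors belong to $\cR$.

The \emph{rank} of $I$ is the least $i\geq 0$ such that $I$ is not $(i+1)$-resonant. It is at most $d$. Let $I^*$ be a point of the solution, of rank $i$. It is $i$-resonant; let $\Lambda$ be spanned by the corresponding vectors. Any integer vector $m\notin\Lambda$ with $|m|\le K$ satisfies $|m\cdot\Omega(I^*)|>\delta_{i+1}$. For large $C_1$, it therefore satisfies
\begin{equation}\label{gap}
|m\cdot\Omega(I)|\ge\delta_{i+1}/2\qquad\text{for all complex $I$ with }|I-I^*|<r_i .
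\end{equation}

Suppose that within a time $2^{\sqrt K}$ the solution reaches a first point $I^{**}$ at distance $r_i/4$ from $I^*$. Put $w=I^{**}-I^*$. By \eqref{sizes}, \eqref{gap} and Lemma~\ref{tech}, the distance from $w$ to $\Lambda$ is $O(\eps^{1/2})$. This is impossible if $i=0$. If $i\ge1$, condition $(D)$ gives
\begin{equation}\label{lower}
\|\Pi_\Lambda Aw\|\ge cK^{-\nu}r_i-C\eps^{1/2}\ge c'K^{d+1}\delta_i .
\end{equation}
If $I^{**}$ were $i$-resonant, its vectors would lie in $\Lambda$ by \eqref{gap}, and would span $\Lambda$. The Gram determinant of independent integer vectors is at least one. By Cramer's rule, both $\Pi_\Lambda\Omega(I^*)$ and $\Pi_\Lambda\Omega(I^{**})$ would then be $O(K^d\delta_i)$. Their difference is $\Pi_\Lambda Aw$, which contradicts \eqref{lower}. Hence $I^{**}$ has rank at most $i-1$.

This can happen at most $d$ times. During a time $2^{\sqrt K}$, in either direction, the rescaled actions thus move by at most $\sum r_i\le C\eps^{1/10}$. The statement follows with any $a<a_0/2$.
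\end{proof}

\subsection{Proof of the theorems}\label{s24}

The transformation $\Phi$ changes the mode energies by $O(E^{3/2})$. We may therefore work with the normal forms of \S\ref{s22}, which are of the type \eqref{general}. All the functions $g_m$ are real, by Lemma~\ref{tree}.

\subsubsection{Proof of Theorem~\ref{transfer}}

Let $v=\pi/N$, and define
\[ k=e_2+e_{M-2}-e_{M+2},\qquad\cT=\{2,M-2,M+2\},\qquad\cT'=\{N-j : j\in\cT\}. \]
The angles $x_j$ for $j\in\cT$ are $v$, $\pi/3-v$ and $\pi/3+v$, so $k\in\cR$. Since $N\ge18$, the sets $\cT$, $\cT'$ and $\{3,N-3\}$ are pairwise disjoint.

\medskip
\noindent\emph{The channel.} As $\beta=3\alpha^2$, formula \eqref{Z4} gives $Am=\frac{\alpha^2}{4N}Bm$ for $m\in\cR$. We have
\[ \langle Bk,k\rangle=\cos2v+\cos(2\pi/3-2v)+\cos(2\pi/3+2v)=0 . \]
Let $\Pi$ be the hyperplane $\langle Bk,I\rangle=0$. It contains the points
\[ J(s)=\sigma e_{M-2}+e_{M+2}+sk,\qquad 0<s<1,\qquad\text{where }\ \sigma=\frac{\cos(\pi/3-2v)}{\cos(\pi/3+2v)}>0 . \]
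Each $J(s)$ is a limit of points of $\Pi\cap(0,\infty)^{N-1}$: one makes the zero coordinates positive and adjusts $I_{M-2}$. Since $B$ is invertible, none of the linear forms $\langle Bm,\cdot\rangle$ with $m\in\cR_5\setminus\{\pm k\}$ vanishes identically on $\Pi$.

\medskip
\noindent\emph{The resonant coefficient.} The quintic monomials with harmonic $\pm k$ are $z_2z_{M-2}\bar z_{M+2}|z_l|^2$ and their conjugates. Thus
\[ g_k(I)=\ell(I)\sqrt{I_2I_{M-2}I_{M+2}},\qquad\ell(I)=\sum_l\ell_lI_l . \]
By \eqref{restrict}, a factor $z_j$ comes from the wave $x_j$ or $\pi-x_j$, and a factor $\bar z_j$ from $-x_j$ or $x_j-\pi$. The quintuples that contribute to $\ell_l$ therefore correspond to the choices of signs for which
\[ \pm2\pm(M-2)\pm(M+2)\pm l\pm l\equiv0\pmod{3M}. \]
The first three terms add up to one of
\[ \pm2,\quad\pm6,\quad\pm(M-2),\quad\pm(M+2)\pmod{3M}. \]
As $M\ge12$, these eight residues are distinct and non-zero. So $\ell_l=0$ unless $2l$ is one of them. For $l\in\cT$, the residue of $2l$ is $4$, $-(M+4)$ or $-(M-4)$, and is not in the list. Hence $\ell(k)=0$.

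For $l=3$ and $l=N-3$, we have $2l\equiv\pm6$, and exactly two quintuples contribute. One is \eqref{quint}, with $\cot^2y=\cot^2x_l$. The other is its image under the reflection, and gives the same contribution. By Proposition~\ref{five}, $\ell_l$ is a non-zero multiple of
\[ \gamma-3\alpha^3(4+\cot^2x_l). \]
Since $\alpha\ne0$ and $\cot^2x_3\ne\cot^2x_{N-3}$, at least one of $\ell_3$ and $\ell_{N-3}$ is non-zero. The vectors $e_3$ and $e_{N-3}$ belong to $\Pi$, so $\ell$ does not vanish identically on $\Pi$.

\medskip
\noindent\emph{Conclusion for general $N$.} Choose $I^0\in\Pi\cap(0,\infty)^{N-1}$ outside the kernels of $\ell$ and of the finitely many forms $\langle Bm,\cdot\rangle$ above. For small $s_0$, conditions $(C.1)$--$(C.3)$ hold. The solutions given by Proposition~\ref{drift} have energy $\eps^2(\omega\cdot I^0+O(\eta))$. Along them, the mode $M+2$ loses the energy $\eps^2(\omega_{M+2}s_0+O(\eta))$. For small $\eta$, this proves the inequality of the theorem with any constant
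\begin{equation}\label{const}
c<\frac{\omega_{M+2}\,s_0}{\omega\cdot I^0}.
\end{equation}
By continuity in $\eps$, every small energy is attained. For the last assertion, take $\eps^2=E/(2\omega\cdot I^0)$. Our initial conditions then lie in $\{H\le E\}$ and have volume at least $c\,\eps^{2N-1}$, while $\{H\le E\}$ has volume $O(\eps^{2N-2})$.

\medskip
\noindent\emph{A long segment.} Assume now that $N$ does not divide $420$. We claim that, for every $m\in\cR_5\setminus\{\pm k\}$,
\begin{equation}\label{alt}
\langle Bm,k\rangle=0,\qquad\text{or}\qquad\langle Bm,J(s)\rangle\ne0\ \text{ for all }0<s<1 .
\end{equation}
The first alternative holds if $m$ vanishes on $\cT\cup\cT'$, so suppose that it does not.

We use two facts on minimal vanishing sums of roots of unity \cite{Man,CJ}. If such a sum has at most ten terms, the ratio of any two of them is a $210$-th root of unity. If it has at most five terms, they form an opposite pair, a regular triangle or a regular pentagon.

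The relation $\sum m_j(e^{ix_j}-e^{-ix_j})=0$ is a vanishing sum of at most ten roots of unity. Let $\mu_q$ be the group of $q$-th roots of unity. By the first fact, the terms that lie in the coset $\mathcal C=e^{iv}\mu_{420}$ add up to zero. By our assumption on $N$, this coset is disjoint from its conjugate. So at most one of $e^{\pm ix_j}$ lies in $\mathcal C$. Exactly one does if $j\in\cT\cup\cT'$, and it then lies in $e^{iv}\mu_{12}$. We obtain a non-empty vanishing sum of at most five terms, no two of which are opposite. It is a triangle or a pentagon. Its vertices come from distinct indices $j$, with $m_j=\pm1$.

Suppose that it is a triangle. Taking imaginary parts, we see that these three entries of $m$ form an element of $\cR$. The other entries form an element of $\cR$ of norm at most two, which is zero because the frequencies are positive and distinct. A triangle is determined by one vertex. Hence, up to sign, $m$ is $k$ or
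\[ k^*=e_{N/3-2}+e_{N/3+2}-e_{N-2}, \]
the resonance supported on $\cT'$. The first alternative in \eqref{alt} holds, because
\[ \langle Bk^*,k\rangle=2\big(\sin2v-\sin(2\pi/3-2v)+\sin(2\pi/3+2v)\big)=0 . \]

Suppose that it is a pentagon. Only one vertex can lie in $e^{iv}\mu_{12}$, so the support of $m$ meets $\cT\cup\cT'$ in a single index $j$. Then $\langle Bm,J(s)\rangle$ equals $\pm\cos(2x_j)J_j(s)$ if $j\in\cT$, and $\pm2\sin(2x_j)J_{N-j}(s)$ if $j\in\cT'$. Neither is zero. This proves \eqref{alt}.

Fix a small $\delta>0$. Choose $I^0$ as before, and very close to $J(\delta)$. Put $s_0=1-2\delta$. The form $\ell$, and the forms that satisfy the first alternative in \eqref{alt}, are constant and non-zero on $\Sigma$. The other forms do not vanish on $\Sigma$, by continuity. So $(C.1)$--$(C.3)$ hold, and the bound \eqref{const} can be made arbitrarily close to
\begin{equation}\label{fraction}
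\big(1+\sigma\,\omega_{M-2}/\omega_{M+2}\big)^{-1}.
\end{equation}
For $N=18$ we have $\sigma\omega_{M-2}/\omega_{M+2}<3.7$. For $N\ge21$ we have $\sigma<3.3$ and $\omega_{M-2}<\omega_{M+2}$. In both cases \eqref{fraction} is greater than $1/5$. \qed

\subsubsection{Proof of Theorem~\ref{stab}}

By Proposition~\ref{confine}, we only have to verify $(D)$, with $d=N-1$. For $w$ in the real span of $\cR$, formula \eqref{Z4} gives
\begin{equation}\label{onR}
8N\langle Aw,w\rangle=(3\alpha^2-\beta)\|w\|^2+(\beta-\alpha^2)\langle Bw,w\rangle .
\end{equation}

\noindent\emph{Almost all parameters.} Put $\lambda=\beta/\alpha^2$. The eigenvalues of $\Pi_\Lambda A$ on $\Lambda$ are
\[ \frac{\alpha^2}{8N}\big(2-(\lambda-1)(1-\mu)\big), \]
where $\mu$ runs over the eigenvalues of $\Pi_\Lambda B$ on $\Lambda$. These do not depend on $\lambda$. For given $K$, there are $O(K^{d^2})$ such numbers $\mu$.

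Restrict $\lambda$ to a bounded interval. The inequality $|2-(\lambda-1)(1-\mu)|<K^{-\nu}$ forces $|1-\mu|$ to be bounded below, so it confines $\lambda$ to an interval of length $O(K^{-\nu})$. If $(D)$ fails, then for every $\nu$ the number $\lambda$ lies in one of these intervals for infinitely many $K$. Such numbers form a set of Hausdorff dimension at most $(d^2+1)/\nu$. Letting $\nu\to\infty$ proves the first assertion.

\medskip
\noindent\emph{The explicit cases.} Extend $w\in\cR$ to a function on $\Z/4N\Z$ by the rules
\[ w_0=w_N=0,\qquad w_{-j}=-w_j,\qquad w_{2N-j}=w_j . \]
Then $w_{j+2N}=-w_j$, and the polynomial $W(X)=\sum_{j=0}^{2N-1}w_jX^j$ vanishes at $e^{i\pi/2N}$.

If $N$ is a power of $2$, the minimal polynomial of this root is $X^{2N}+1$. So $\cR=\{0\}$, and $(D)$ is trivially satisfied.

If $N$ has exactly one odd prime divisor $p$, the minimal polynomial is $(X^{2N}+1)/(X^h+1)$, with $h=2N/p$. Hence $X^{2N}+1$ divides $(X^h+1)W(X)$, which means that
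\begin{equation}\label{anti}
w_{j+h}=-w_j .
\end{equation}
If $N=p$, then $h=2$, and $w_0=w_N=0$ gives $w=0$. This proves (i).

In general, \eqref{anti} extends by linearity to the real span of $\cR$. We have
\[ \langle Bw,w\rangle=w_{N/2}^2+\frac14\sum_{j\in\Z/4N\Z}\Big(w_j^2\cos\frac{j\pi}N-2w_jw_{N-j}\sin\frac{j\pi}N\Big). \]
Replacing $j$ by $j+h$ leaves $w_j^2$ and $w_jw_{N-j}$ unchanged, and adds $2\pi/p$ to the angle. Averaging over $p$ such shifts shows that the sum is zero. If $N$ is odd, the form \eqref{onR} is therefore $(3\alpha^2-\beta)\|w\|^2$. A definite form satisfies $(D)$, and this proves (ii).

If $N$ is even, $w_j^2$ takes the value $w_{N/2}^2$ at the $4p$ distinct points of $\pm N/2+h\Z$. Thus $w_{N/2}^2\le\|w\|^2/p\le\|w\|^2/3$. On unit vectors, the form \eqref{onR} then lies between $3\alpha^2-\beta$ and $\frac23(4\alpha^2-\beta)$. It is definite if $\beta\notin[3\alpha^2,4\alpha^2]$, which proves (iii). \qed

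\subsubsection{Proof of Theorem~\ref{periodic}}

Take $v=-2\pi m/L$ and $y=3\pi m/L$ in \eqref{quint}. Since $L$ is odd and does not divide $15m$, the four numbers $|\sin v|$, $|\sin(v\pm2\pi/3)|$ and $|\sin y|$ are distinct and non-zero. To a wave $x$, associate the vector $e_x$ if $\sin x>0$, and $-e_{-x}$ otherwise. Let $k\in\cR_5$ be the sum of the five vectors. It has five entries equal to $\pm1$. The function $g_k$ comes from a single monomial. Its coefficient is non-zero by Proposition~\ref{five}, because $\gamma=0$ and $\beta>\alpha^2$. So $(C.2)$ holds on any segment in the open orthant.

By \eqref{Z4per}, $2LA$ acts on $\cR$ as the diagonal matrix with entries $d_x=\alpha^2-(\beta-\alpha^2)\sin^2x$. By \eqref{ratio},
\[ 2L\langle Ak,k\rangle=5\alpha^2-(\beta-\alpha^2)\big(\tfrac32+2\sin^2y\big)=0 . \]
The equation $d_x=0$ is equivalent to $5\cos2x=2\cos2y$. Now $e^{2ix}$ and $e^{2iy}$ are roots of unity of odd order, different from $1$. Hence $2\cos2x$ and $2\cos2y$ are algebraic units, and their ratio cannot be $2/5$. The diagonal matrix is therefore invertible.

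The waves $y$ and $y+\pi$ give two opposite non-zero entries of $Ak$. So the hyperplane $\langle Ak,I\rangle=0$ meets the open orthant. By invertibility, a generic point $I^0$ of this intersection and a small $s_0$ satisfy $(C.1)$ and $(C.3)$. Exactly one of the two modes of frequency $2|\sin v|$ belongs to the support of $k$. Proposition~\ref{drift} now gives the result, as in the proof of Theorem~\ref{transfer}. \qed

\appendix

\section{Technical estimates}

The following averaging lemma is of a standard type; compare \cite{FGB,Pos}. We include a proof because we need it in Cartesian coordinates, with constants independent of the linear part of $h$. We treat $z$ and $\bar z$ as independent complex variables $z,z^*$, so that $I_j=z_jz_j^*$.

\begin{lemma}\label{tech}
Let $h$ be a real polynomial in $I$, and let $\Omega=\nabla h$. Let $f$ be real on real points, and holomorphic and bounded by $C_0$ for $|z|,|z^*|<\rho+2$. There are constants $c,C$, depending only on $d,\rho,C_0$, with the following property.

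Let $I^*\in\R^d$ and $0<r\le1$. Let $K=n^2$ for an integer $n\ge C$, and let $\Lambda$ be a subspace spanned by integer vectors. Assume that $\eps K^{2d+1}\le cr^3$, and that
\[ |m\cdot\Omega(I)|\ge r\qquad\text{for }\ m\in\Z^d\setminus\Lambda,\ \ |m|\le K,\ \ I\in\C^d,\ \ |I-I^*|<r . \]
Suppose that a real solution of $h+\eps f$ satisfies $|z|\le\rho$ and $|I-I^*|\le r/4$ on a time interval of length at most $2^n$. Then, for all $t,t'$ in this interval,
\[ \operatorname{dist}\big(I(t)-I(t'),\Lambda\big)\le C\eps K^{d+1}r^{-2}. \]
\end{lemma}

\begin{proof}
For real $0\le i\le n$, consider the domains
\[ \mathcal D_i=\Big\{|z|,|z^*|<\rho+2-\frac in,\quad|I-I^*|<r-\frac{ir}{2n}\Big\}. \]
The polydisc of radius $\sigma=c'r/n$ about any point of $\mathcal D_{i+1/3}$ is contained in $\mathcal D_i$. The domains are invariant under translations of the angles. So a bounded holomorphic function $F$ on $\mathcal D_i$ has Fourier components $F_m$, each bounded by $\sup|F|$. Translating the angles by imaginary amounts of order $1/n$, which does not change $I$, we get $|F_m|\le e^{-c'|m|/n}\sup|F|$ on $\mathcal D_{i+1}$.

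Put $\eta_i=2^{-i}C_0\eps$. Suppose that after $i$ steps the Hamiltonian on $\mathcal D_i$ is $h+G_i+f_i$, where $G_i$ has only harmonics in $\Lambda$, $|G_i|\le\sum_{j<i}\eta_j$, and $|f_i|\le\eta_i$. Write
\[ f_i=f^\Lambda+f^{\le}+f^{>}. \]
Here $f^\Lambda$ contains the harmonics in $\Lambda$, and the other two terms contain the remaining harmonics with $|m|\le K$ and $|m|>K$. The function $f^\Lambda$ is an average of $f_i$ over a subtorus, so $|f^\Lambda|\le\eta_i$. Since $K=n^2$, we have $|f^>|\le\eta_i/4$ on $\mathcal D_{i+1}$ for large $n$.

Dividing each harmonic of $f^\le$ by $\sqrt{-1}\,m\cdot\Omega(I)$, we solve $\{h,\chi\}=-f^\le$ on $\mathcal D_i$, with $|\chi|\le CK^d\eta_i/r$. By Cauchy's inequality, the flow $\phi^t$ of $\chi$ moves the points of $\mathcal D_{i+1}$ by at most $CK^{d+1}\eta_ir^{-2}$ for $|t|\le1$. By the smallness assumption, they stay in $\mathcal D_{i+1/3}$. Taylor's formula gives
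\[ (h+G_i+f_i)\circ\phi^1=h+(G_i+f^\Lambda)+f^>+\int_0^1\{G_i+f_i-(1-t)f^\le,\chi\}\circ\phi^t\,dt . \]
The integral is bounded by
\[ C\sigma^{-2}\cdot K^d\eps\cdot K^d\eta_i/r\le C\eps K^{2d+1}r^{-3}\eta_i\le\eta_i/4 . \]
This completes the induction step.

After $n$ steps, the remainder is bounded by $2^{-n}C_0\eps$. The displacements add up to at most $C\eps K^{d+1}r^{-2}$, which is small compared with $r$. Applying the inverse flows in turn, we carry the given solution to a solution of $h+G_n+f_n$ that stays at distance at least $c'r$ from the boundary of $\mathcal D_n$. For a unit vector $w$ orthogonal to $\Lambda$, the function $w\cdot I$ commutes with $h+G_n$. Its time derivative along this solution is therefore $O(2^{-n}\eps/r)$. Integrating and returning to the original coordinates proves the lemma.
\end{proof}

\end{document}
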